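\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\g{\mathfrak g}
\newcommand\M{\mathfrak M}
\newcommand\Z{\mathfrak Z}
\newcommand\X{\mathfrak X}
\newcommand\cE{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cT{\mathcal T}
\newcommand\sI{\mathsf I}
\newcommand\sJ{\mathsf J}
\newcommand\eps{\varepsilon}
\newcommand\bra[1]{\langle #1|}
\newcommand\ket[1]{|#1\rangle}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\CT{CT}
\title[Quiver varieties and vertex operators of arbitrary level]{Quiver varieties with multiplicities and\\ vertex operators of arbitrary level}
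\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every simple Lie algebra and every positive integer level, we express the correlators of perfect vertex operators of the untwisted quantum affine algebra as equivariant Euler characteristics on tensor product quiver varieties with multiplicities. The rational limit of this formula involves equivariant volumes, and extends a result of Zinn-Justin for type A and level $1$.
\end{abstract}
\maketitle

\section{Introduction}
Polynomial solutions of the quantum Knizhnik--Zamolodchikov ($q$KZ) equation carry geometric information. In \cite{DZ,RTVZ}, the rational level $1$ solutions for $\mathfrak{sl}_k$ were matched with multidegrees of orbital varieties. Zinn-Justin \cite{ZJ} then found, with a sketch of proof, that the equivariant volumes of all tensor product quiver varieties of type A are correlators of level $1$ vertex operators, and asked for extensions to other Dynkin diagrams, simply laced or not, and to $K$-theory. For $\mathfrak{sl}_2$ at level $1$, a $K$-theoretic version was conjectured and partly proved in \cite{KZ}. At higher level, \cite{FZ} gives contour integrals for $\mathfrak{sl}_2$, but we know of no geometric formula, even in that case.

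Here we prove such a formula for every simple Lie algebra $\g$ and every level $\ell\ge1$, in $K$-theory (Theorem~\ref{thm:main}). It covers all components of the vertex operators, an arbitrary highest weight vector as ket, and an arbitrary bra. The preprojective algebra is replaced with its generalization by Geiss, Leclerc and Schr\"oer \cite{GLS}, and the level becomes the scale of their symmetrizer. The bra becomes a $K$-class on a scheme of quiver representations with nilpotent loops. For extremal bras, which are those of \cite{ZJ}, this class is explicit, and its leading term is the fundamental class of the largest component of that scheme.

Potentials like ours have been used to construct level zero objects, namely $q$-characters, Kirillov--Reshetikhin modules and $R$-matrices \cite{HL,BZ,VV,COZZ}. What we add is their relation with vertex operators of positive level. Section~2 sets up the geometry. Section~3 constructs the vertex operators, proves the theorem, and takes its rational limit. Appendix~A contains three examples.

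\section{Quiver varieties}
\subsection{Definition}
Let $I$ be the set of nodes of the Dynkin diagram of $\g$, and let short roots have square length $2$. Put $b_{ij}=(\alpha_i,\alpha_j)$, $d_i=b_{ii}/2$, $\alpha_i^\vee=\alpha_i/d_i$ and $r=\max d_i$. For adjacent nodes $i\sim j$, put $g_{ij}=-b_{ij}/d_i$, so that $g_{ij}$ or $g_{ji}$ is $1$, and choose signs $\sigma_{ij}=-\sigma_{ji}$. The level $\ell$ enters through
\[
n_i=\ell r/d_i,\qquad q_i=q^{d_i},\qquad \gamma=q^{\ell r}=q_i^{n_i}.
\]
Fix $m_1,\ldots,m_N\in I$. Let $W_i$ have a basis indexed by $\{p:m_p=i\}$, let $\mu_i=\dim W_i$, and let $V_i$ be a vector space of dimension $v_i$. Let $R$ be the space of linear maps
\[
\eps_i:V_i\to V_i,\qquad B_{ij}:V_j\to V_i\quad(i\sim j),\qquad \sI_i:W_i\to V_i,\qquad \sJ_i:V_i\to W_i .
\]
A point is \emph{stable} if the image of $\sI$ generates $V=\bigoplus V_i$ under $\eps$ and $B$. The group $G=\prod GL(V_i)$ acts freely on stable points. We set
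\[
F=\sum_{i}\sum_{j\sim i}\sigma_{ij}\tr(\eps_i^{g_{ij}}B_{ij}B_{ji})+\sum_i\tr(\sJ_i\eps_i^{n_i}\sI_i),
\qquad \M=(\operatorname{Crit}F)^{\rm st}/G .
\]
On stable points the critical equations are
\begin{gather}
\eps_i^{n_i}=0,\qquad \eps_i^{g_{ij}}B_{ij}-B_{ij}\eps_j^{g_{ji}}=0,\label{eq:H}\\
\sum_{j\sim i}\sigma_{ij}\sum_{a+b=g_{ij}-1}\eps_i^aB_{ij}B_{ji}\eps_i^b+\sum_{a+b=n_i-1}\eps_i^a\sI_i\sJ_i\eps_i^b=0 .\label{eq:mom}
\end{gather}
With $\sI\sJ$ omitted, these relations define the generalized preprojective algebra $\Pi$ of the transposed Cartan matrix, with symmetrizer $(n_i)$. It is finite-dimensional \cite{GLS}. If $\g$ is simply laced and $\ell=1$, then $\eps=0$ and $\M$ is Nakajima's quiver variety.

Write $z_p$ for the characters of the basis vectors of $W$, and $w_k$ for those of a basis of $V$. We let $\mathbf T=(\C^\times)^N\times\C^\times_q$ act so that a matrix entry from a line of character $x$ to a line of character $y$, seen as a function on $R$, has character $c\,x/y$. Here $c=q_i^{-2},\ q^{-b_{ij}},\ 1,\ \gamma^2$ for $\eps_i,B_{ij},\sI_i,\sJ_i$ respectively. Then $F$ is invariant.

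\subsection{Combinatorial data}
Put $\mu=\sum_p\omega^\vee_{m_p}$, $|v|=\sum v_i$ and $\mathsf e(v)=\sum_{\sigma_{ij}=1}v_iv_j$. A \emph{Jordan type} $\nu$ is a collection of partitions $\nu^i$ of the $v_i$. It is \emph{allowed} if the parts of $\nu^i$ are at most $n_i$. The \emph{extremal case} is the one where $v_i=n_i\beta_i$ with integers $\beta_i\ge0$. We then write
\[
\beta=\sum_i\beta_i\alpha_i^\vee,\qquad\lambda=\mu-\beta,\qquad D=\tfrac{\ell r}{2}\big((\mu,\mu)-(\lambda,\lambda)\big),
\]
and let $\nu_0$ be the Jordan type with $\beta_i$ parts equal to $n_i$ at node $i$.

A \emph{word} $s$ is a shuffle of red letters $p=1,\ldots,N$ and black letters $k=1,\ldots,|v|$, both numbered from left to right; the colors are borrowed from Webster \cite{We}. The red letter $p$ has node $m_p$. The black letter $k$ has a node $i_k$ and a mode $l_k\in\mathbb Z$, and node $i$ occurs $v_i$ times among black letters. We write $k\prec p$ or $p\prec k$ if the two letters have the same node and the first stands to the left of the second.

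\subsection{Representations with nilpotent loops}
Let $R^+$ be the space of the $\eps_i$ and of the $B_{ij}$ with $\sigma_{ij}=1$, and let $\X\subset R^+$ be the subscheme defined by \eqref{eq:H}. Write $K(\X)$ for the Grothendieck group of $G\times\C^\times_q$-equivariant coherent sheaves on $\X$. The image of $\cE\in K(\X)$ in $K(R^+)$ is $P_\cE(w)[\cO_{R^+}]$ for a unique Laurent polynomial $P_\cE$, symmetric in the variables of each node.

For an allowed $\nu$, consider flags $V_i=V_i^0\supset V_i^1\supset\cdots$ such that $\dim V_i^h/V_i^{h+1}$ is the number of parts of $\nu^i$ exceeding $h$. The points of $R^+$ with
\[
\eps_iV_i^h\subset V_i^{h+1},\qquad B_{ij}V_j^{g_{ji}h}\subset V_i^{g_{ij}h}\qquad(h\ge0)
\]
form a vector bundle over the variety of such flags. On its total space, $\eps_i^{g_{ij}}B_{ij}-B_{ij}\eps_j^{g_{ji}}$ is a section of the bundle of maps sending each $V_j^{g_{ji}h}$ to $V_i^{g_{ij}(h+1)}$. Tensor the Koszul complex of these sections with a virtual representation $A$ of $\prod GL(V_i^h/V_i^{h+1})$, and push its homology forward. This defines $\cE_\nu[A]\in K(\X)$.

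A coordinate flag assigns a height $h_k$ to each $w_k$. Localization on the flag variety gives
\begin{equation}\label{eq:P}
P_{\cE_\nu[A]}=\sum_{h}A|_h\;
\frac{\prod_{i_k=i_{k'},\,h_k\le h_{k'}}(1-q_{i_k}^{-2}w_{k'}/w_k)}{\prod_{i_k=i_{k'},\,h_k<h_{k'}}(1-w_{k'}/w_k)}
\prod_{\sigma_{i_ki_{k'}}=1}\big(1-q^{\pm b_{i_ki_{k'}}}w_{k'}/w_k\big).
\end{equation}
Here $\pm$ is the sign of $\lfloor h_k/g_{i_ki_{k'}}\rfloor-\lfloor h_{k'}/g_{i_{k'}i_k}\rfloor$, and the factor is omitted when this difference is zero. In the extremal case we set
\begin{equation}\label{eq:El}
\cE_\lambda=\cE_{\nu_0}[1]\otimes\bigotimes_i(\det V_i)^{\delta_i},\qquad
\delta_i=\beta_i-\mu_i+\sum_{j:\,\sigma_{ij}=1}(n_j-g_{ji})\beta_j .
\end{equation}

\subsection{Tensor product quiver varieties}
Identify the letters of a word $s$ with the basis vectors of $V\oplus W$. Let $R_s\subset R$ consist of the maps sending each letter into the span of the letters strictly to its left, except that $\eps$ may have diagonal entries. It is preserved by the upper triangular Borel subgroup $G_s\subset G$. Define
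\[
Z_s=(R_s\cap\operatorname{Crit}F)^{\rm st}/G_s .
\]
The map $Z_s\to\M$ is proper. The \emph{tensor product variety} $\Z$ is the union of the images of these maps. It is the locus where $(\eps,B)$ is nilpotent and $\sJ\pi\sI$ is strictly upper triangular for every path $\pi$. Indeed, at such a point the submodules generated by the first $p$ red letters can be refined to a composition series. For simply laced $\g$ and $\ell=1$, $\Z$ is thus the variety of \cite{Na,ZJ}.

In general $\Z$ has excess dimension (Appendix~A), so we need virtual structure sheaves. We take them from Hochster's theta pairing \cite{Ho}. Assume that $V\neq0$ and that stable points exist, so that $F\ne0$. Let $\cE$ be an equivariant sheaf on $\X$, pulled back to $R$. The function $F$ vanishes on $R_s$ and lies in the ideal of $\X$. Hence $\cT_m=\Tor_m^{\cO_R/(F)}(\cO_{R_s},\cE)$ is defined. Since $F$ is invariant, the change of rings sequence
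\[
\cdots\to\cT_{m-1}\to\Tor_m^{\cO_R}(\cO_{R_s},\cE)\to\cT_m\to\cT_{m-2}\to\cdots
\]
is $G_s\times\mathbf T$-equivariant. For large $m$ it gives $\cT_m\cong\cT_{m-2}$. Moreover $\cT_m$ then vanishes wherever $dF\neq0$, because $\cO_R/(F)$ is regular there. Restricting to stable points, we obtain
\[
\cO_s(\cE)=[\cT_{2m}]-[\cT_{2m+1}]\in K^{\mathbf T}(Z_s),\qquad m\gg0,
\]
which is additive in $\cE$. (For $V=0$ put $\cO_s(\cE)=\cE$.) The alternating sum of the same sequence shows that
\begin{equation}\label{eq:theta}
\cO_s(\cE)=\sum_m(-1)^m[\Tor_m^{\cO_R}(\cO_{R_s},\cE)]
\end{equation}
as classes supported on the larger set $R_s\cap\operatorname{supp}\cE$.

Each $w_k$ defines a line bundle on $Z_s$. We shall use the signed line bundle class
\[
\cL_s=\prod_kw_k^{l_k}\prod_{k<k',\ i_k\sim i_{k'}}\frac{\sigma_{i_ki_{k'}}}{w_k}\ \prod_{p\prec k}\Big(-\frac{\gamma w_k}{z_p}\Big).
\]

\subsection{Euler characteristics and multidegrees}
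Choose a basis of $\Pi$ made of paths, and let $q^{\deg\pi}$ be the product of the constants $c$ along a path $\pi$.
\begin{proposition}\label{prop:poly}
For any $\mathcal G\in K^{\mathbf T}(Z_s)$, the product of $\chi(Z_s,\mathcal G)$ with
\[
\mathcal D(z)=\prod_{p<p'}\ \prod_{\pi:\,m_{p'}\to m_p}\big(1-\gamma^2q^{\deg\pi}z_{p'}/z_p\big),
\]
where $\pi$ runs over basis paths, is a Laurent polynomial with integer coefficients.
\end{proposition}
\begin{proof}
The map $Z_s\to R/\!/G$ is proper. The $G$-invariants are generated by traces of cycles, which vanish on $Z_s$, and by the entries $(\sJ\pi\sI)_{pp'}$, which vanish unless $p<p'$. Reduce $\pi$ to basis paths using \eqref{eq:H} and \eqref{eq:mom}. Each extra term $\sI\sJ$ produces a product of entries with fewer letters $B$. By induction, the entries of basis paths already define a proper map from $Z_s$ to a vector space, whose Hilbert series is $1/\mathcal D$.
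\end{proof}
Thus $\mathcal D\chi$ is the $K$-theoretic counterpart of a multidegree. To compute it, put
\[
\Omega_s=\frac{\prod_{k<k',\,i_k=i_{k'}}(1-w_{k'}/w_k)}
{\prod_{k<k',\,b_{i_ki_{k'}}\ne0}(1-q^{-b_{i_ki_{k'}}}w_{k'}/w_k)\ \prod_{k\prec p}(1-z_p/w_k)\ \prod_{p\prec k}(1-\gamma^2w_k/z_p)} .
\]
Let $\CT$ be the constant term in $w$ after expanding these denominators as geometric series. Call a rational function \emph{small} if, for every nonempty set $\Sigma$ of black letters, it is $O(t)$ under $w_k\mapsto tw_k$ ($k\in\Sigma$), $t\to0$.

\begin{lemma}\label{lem:ct}
Let $\cE\in K(\X)\otimes\Q(q)[z_1,\ldots,z_N]$. If $P_\cE\cL_s\Omega_s$ is small, then
\[
\chi(Z_s,\cO_s(\cE)\otimes\cL_s)=\prod_k(1-q_{i_k}^{-2})^{-1}\,\CT(P_\cE\cL_s\Omega_s).
\]
\end{lemma}
\begin{proof}
Let $Y_s\subset R_s^{\rm st}/G_s$ be the smooth subvariety where the diagonal of $\eps$ vanishes. As above, it is proper over a vector space with coordinates of characters $q^\ast z_{p'}/z_p$, $p<p'$. So Euler characteristics on $Y_s$ are defined as Laurent series in the $z_{p+1}/z_p$. The sheaves in \eqref{eq:theta} are supported on $Y_s$, since $\eps$ is nilpotent on $\X$. Tensoring with the Koszul complex of the diagonal entries gives
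\begin{equation}\label{eq:Y}
\chi(Z_s,\cO_s(\cE)\otimes\cL_s)=\prod_k(1-q_{i_k}^{-2})^{-1}\chi(Y_s,P_\cE\cL_s).
\end{equation}

Now $Y_s$ is a vector bundle over its subvariety $Y'_s=\{\sJ=0\}$. Functions on the fibers contribute the expansion of the factors $p\prec k$ of $\Omega_s$, which we treat one monomial at a time. This preserves smallness.

Let $s'$ be $s$ without its first black letter, of node $i$, and let $V'$ be the quotient of $V$ by that letter. For nilpotent $(\eps,B)$, stability means that $(\eps,B,\sI)$ is jointly surjective. Hence $Y'_s\to Y'_{s'}$ is the bundle of line quotients $w_1$ of
\[
\mathcal K=\ker\Big(\bigoplus_{1\prec p}z_p\ \oplus\ q_i^{-2}V_i'\ \oplus\ \bigoplus_{j\sim i}q^{-b_{ij}}V_j\longrightarrow V_i'\Big).
\]
The pushforward of a Laurent polynomial $A(w_1)$ is the constant term of $A/\Lambda_{-1}(\mathcal K/w_1)$ at $w_1=\infty$ minus its constant term at $w_1=0$.

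Iterating, we get a signed sum over the set $\Sigma$ of variables expanded at $0$. The term $\Sigma=\emptyset$ is $\CT$. In any other term, each factor involving exactly one variable of $\Sigma$ is expanded in increasing powers of that variable. By smallness all resulting monomials have positive total degree in the variables of $\Sigma$, so there is no constant term.
\end{proof}

\section{Vertex operators and the quantum Knizhnik--Zamolodchikov equation}
\subsection{Kirillov--Reshetikhin modules}
Let $U$ be the quantum affine algebra over $\Q(q)$, without degree operator. Its generators are $e_j,f_j,K_j^{\pm1}$ for $j\in I\cup\{0\}$, with
$\Delta e_j=e_j\otimes1+K_j\otimes e_j$ and $\Delta f_j=f_j\otimes K_j^{-1}+1\otimes f_j$.
The central element $C=K_\delta$ acts by $\gamma$ at level $\ell$.

We use the Drinfeld currents $x_i^\pm(w)=\sum_lx^\pm_{i,l}w^{-l}$ and bosons $a_{i,k}=(q_i-q_i^{-1})C^{k/2}h_{i,k}$. For $k>0$, let $\mathsf B(k)$ be the matrix $(q^{kb_{ij}}-q^{-kb_{ij}})$ and put $a^*_{i,\pm k}=k\sum_j\mathsf B(k)^{-1}_{ij}a_{j,\pm k}$. Put also $\sum_{k\ge0}\psi^\pm_{i,\pm k}u^k=K_i^{\pm1}\exp(\pm\sum_{k>0}a_{i,\pm k}u^k)$. Apart from weights and Serre relations, the relations are
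\begin{gather*}
[a^*_{i,k},a_{j,k'}]=\delta_{ij}\delta_{k,-k'}(C^k-C^{-k}),\qquad
[x^+_{i,k},x^-_{j,l}]=\delta_{ij}\frac{C^{-l}\psi^+_{i,k+l}-C^{-k}\psi^-_{i,k+l}}{q_i-q_i^{-1}},\\
[a^*_{i,\pm k},x_j^\pm(w)]=\pm\delta_{ij}w^{\pm k}x_j^\pm(w),\qquad
[a^*_{i,\mp k},x_j^\pm(w)]=\pm\delta_{ij}(Cw)^{\mp k}x_j^\pm(w)\quad(k>0),\\
(w-q^{\pm b_{ij}}w')\,x_i^\pm(w)x_j^\pm(w')=(q^{\pm b_{ij}}w-w')\,x_j^\pm(w')x_i^\pm(w).
\end{gather*}
Let $U^+$ be generated by all the $e_j$. The Drinfeld--Beck isomorphism \cite{Be} has the following properties:
\begin{itemize}
\item $e_i=x^+_{i,0}$ and $f_i=x^-_{i,0}$ for $i\in I$;
\item $x^+_{i,k}$, $a_{i,k}$ and $C^kK_i^{-1}x^-_{i,k}$ lie in $U^+$ for $k>0$;
\item $K_0^{-1}e_0$ is a polynomial in the $x^-_{i,0},x^-_{i,1},C^{\pm1}$, and $K_0f_0$ is one in the $x^+_{i,0},x^+_{i,-1},C^{\pm1}$.
\end{itemize}
We need a single coproduct formula, cf.\ \cite{Da}:\footnote{Write $x^-_{i,1}=C^{-1}K_iE_i$. The last relation above gives $K_i[E_i,f_j]=-K_j[E_j,f_i]$ for $j\in I$. Since $[U^+,f_j]\subset U^+K_j\oplus U^+K_j^{-1}$, the $K_j^{-1}$ part of $[E_i,f_j]$ vanishes. This means that no term of $\Delta E_i$ has $e_j$ as the $U^+$ part of its first factor. By coassociativity the same holds for nonconstant polynomials in the $e_j$, $j\in I$. So, apart from the term $CK_i^{-1}\otimes E_i$, the single $e_0$ in $E_i$ goes to the first factor.}
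\begin{equation}\label{eq:cop}
\Delta x^-_{i,1}\in x^-_{i,1}\otimes C^{-1}K_i+1\otimes x^-_{i,1}+\sum_{j\in I}U\otimes Ue_j .
\end{equation}

Let $L_a(z)$ be the Kirillov--Reshetikhin module of highest weight $n_a\omega_a$. It is the simple finite-dimensional module generated by a vector $\mathbf u_a$ with
\[
x^+_{i,k}\mathbf u_a=0,\qquad K_i\mathbf u_a=\gamma^{\delta_{ia}}\mathbf u_a,\qquad x^-_{i,k}\mathbf u_a=z^kf_i\mathbf u_a .
\]
We shall recognize it by adapting the right-negativity argument of \cite{FM}.

\begin{lemma}\label{lem:KR}
Let $y\neq0$ be a vector of a $U$-module with $C=1$, such that $f_0y=0$ and, for $i\in I$,
\[
e_iy=0,\qquad K_iy=\gamma^{\delta_{ia}}y,\qquad f_i^{n_a\delta_{ia}+1}y=0,\qquad x^-_{i,1}y=zf_iy .
\]
Then $Uy\cong L_a(z)$, with $y\mapsto\mathbf u_a$.
\end{lemma}
\begin{proof}
The relation for $[e_i,x^-_{i,1}]$ shows that $y$ is an eigenvector of the $a_{i,1}$. Commuting with $a^*_{i,1}$ gives $x^+_{i,k}y=0$ and $x^-_{i,k}y=z^kf_iy$ for $k\ge0$. So the $\psi^+_{i,k}$ act on $y$ as on $\mathbf u_a$.

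Let $U_{\ge0}$ be generated by all Chevalley generators except $f_0$, or equivalently by the $K_j^{\pm1}$ and the nonnegative modes. Then $\cM=U_{\ge0}y$ is spanned by products of the $x^-_{i,k}$, $k\ge0$, applied to $y$, and is integrable over $U_q(\g)$. We claim that it is simple.

Otherwise some weight space of $\cM$ below that of $y$ has a nonzero subspace $\mathcal N$ of vectors killed by all $x^+_{i,k}$, $k\geq 0$. Index the vectors $x^-_{i_1,l_1}\cdots x^-_{i_n,l_n}y$ of this weight space by the monomials $\prod w_k^{l_k}$. Up to an additive constant, $-a^*_{i,m}$ acts as the power sum $\sum_{i_k=i}w_k^m$. So $\mathcal N$ is a finitely generated module over the polynomials symmetric in the variables of each node. It is killed by $\prod_{i_k=a}(w_k-z)$, as one sees from the rightmost factor. Choose a point $(w_k)$ of its support; some variable of node $a$ equals $z$ there.

Define $\mathcal P_i(u)=1+\cdots$ by $\mathcal P_i(q_i^{-2}u)/\mathcal P_i(u)=\exp\sum_{k>0}a_{i,k}u^k$. On vectors killed by the $x^+_{i,k}$, $k\geq0$, its $m$th coefficient acts as a multiple of $K_i^{-m}e_i^m(x^-_{i,1})^m$ \cite[Prop.~3.5]{CP}. The $x^\pm_{i,k}$, $k\ge0$, generate from $\mathcal N$ an integrable $U_{q_i}(\mathfrak{sl}_2)$-module whose weights are bounded above, hence below. So $(x^-_{i,1})^m\mathcal N=0$ for large $m$, and $\mathcal P_i$ is a polynomial at our point. Its value there is
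\[
\prod_{h=0}^{n_a-1}(1-q_a^{-2h}zu)^{\delta_{ia}}\ \frac{\prod_{i_k\sim i}\prod_{h=0}^{g_{ii_k}-1}(1-q^{-b_{ii_k}}q_i^{-2h}w_ku)}{\prod_{i_k=i}(1-w_ku)(1-q_i^2w_ku)} .
\]
Among the variables of the form $w_k=zq^{c_k}$, $c_k\in\mathbb Z$, choose one maximizing $c_k+d_{i_k}$, and take $i=i_k$. The maximum is at least $d_a$, and $-b_{ij}<d_i+d_j$. Hence the factor $1-q_i^2w_ku$ does not cancel, a contradiction.

A simple finite-dimensional $U$-module remains simple over the subalgebra generated by the $e_j,K_j^{\pm1}$ \cite[Prop.~3.5]{HJ}. So $\cM$ and $L_a(z)$ are simple $U_{\ge0}$-modules whose highest vectors have the same eigenvalues, and they are isomorphic. Both are spanned by monomials in the $e_j$ applied to a vector killed by $f_0$. Therefore $f_0$ preserves $\cM$ and commutes with the isomorphism.
\end{proof}

\subsection{Exchange relation and vertex operators}
Let $\cB$ be the direct sum of the simple integrable highest weight modules of level $\ell$. Their highest vectors are denoted $\ket\Lambda$, and $\ket0$ is that of weight $\ell\Lambda_0$. We grade $\cB$ by the energy, which is $0$ on $\ket\Lambda$ and is lowered by $l$ by $x^\pm_{i,l}$.

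Translation by $\omega_a^\vee$ in the extended affine braid group shifts the modes of $x_a^\pm$ \cite{Be}. It is a product of Lusztig's automorphisms and a diagram automorphism, so it is implemented by an invertible operator on $\cB$. Multiplying by powers of $\pm z/\gamma$ on weight spaces, we get an operator $S_a(z)$ which commutes with the bosons and satisfies
\[
S_a(z)\,x_i^\pm(w)=\Big(-\frac{z}{\gamma w}\Big)^{\pm\delta_{ia}}x_i^\pm(w)\,S_a(z),\qquad K_iS_a(z)=\gamma^{\delta_{ia}}S_a(z)K_i .
\]
Applying the $S_a(1)^{\pm1}$ to $\ket0$ produces an extremal vector $\ket\lambda$ for each coweight $\lambda$. Within its summand of $\cB$, it spans the lowest energy subspace of finite weight $\ell r\lambda$. That energy is $\ell r(\lambda,\lambda)/2$, up to a constant depending on the summand. Let $\bra\lambda$ be the dual weight vector. Set
\[
T_a(z)=\Gamma_a^-(z)S_a(z)\Gamma_a^+(z),\quad
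\Gamma_a^-(z)=\exp\sum_{k>0}\frac{z^k}{k}a^*_{a,-k},\quad
\Gamma_a^+(z)=\exp\Big(-\sum_{k>0}\frac{\gamma^k}{kz^k}a^*_{a,k}\Big).
\]
This is modeled on the level $1$ bosonization \cite{JM} and on its analogue for $\mathfrak{sl}_2$ at level $\ell$, used in \cite{FZ}. The operator $T_a(z)$ commutes with $x^\pm_i$ for $i\ne a$. It commutes with $x_a^+(w)$ too, since both products equal $(1-z/\gamma w)\Gamma_a^-x_a^+(w)S_a\Gamma_a^+$. Finally
\begin{equation}\label{eq:ope}
x_a^-(w)\Gamma_a^-(z)=\frac{\Gamma_a^-(z)x_a^-(w)}{1-z/w},\qquad
\Gamma_a^+(z)x_a^-(w)=\frac{x_a^-(w)\Gamma_a^+(z)}{1-\gamma^2w/z},
\end{equation}
which gives the exchange relation
\begin{equation}\label{eq:exch}
(w-z)\,x_a^-(w)T_a(z)=(\gamma w-\gamma^{-1}z)\,T_a(z)x_a^-(w).
\end{equation}

\begin{proposition}
There is a unique intertwiner $\Phi_a(z):\cB\otimes L_a(z)\to\widehat\cB$ whose component along $\mathbf u_a$ is $T_a(z)$. Here $\widehat\cB$ is the completion with respect to the energy.
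\end{proposition}
\begin{proof}
Let $U$ act on $\Hom(\cB,\widehat\cB)$ so that evaluation $\cB\otimes\Hom(\cB,\widehat\cB)\to\widehat\cB$ is an intertwiner. It suffices to apply Lemma~\ref{lem:KR} to $T=T_a(z)$. Since $T$ commutes with the $x^+_{i,k}$, it is killed by $f_0$ and by the $e_i$, $i\in I$. Its components between energy eigenspaces are then highest vectors of weight $n_a\omega_a$ in finite-dimensional $U_q(\g)$-modules, so $f_i^{n_a\delta_{ia}+1}\cdot T=0$. By \eqref{eq:cop},
\[
f_i\cdot T=f_iT-\gamma^{-\delta_{ia}}Tf_i,\qquad x^-_{i,1}\cdot T=x^-_{i,1}T-\gamma^{\delta_{ia}}Tx^-_{i,1}.
\]
Both vanish for $i\ne a$, and $x^-_{a,1}\cdot T=zf_a\cdot T$ is the constant term of \eqref{eq:exch}.
\end{proof}
Each summand of $\cB$ is mapped to the completion of a single summand. Following \cite{ZJ}, we call these vertex operators \emph{perfect}.

\subsection{Correlators}
For a weight vector $\bra\xi$ of the restricted dual of $\cB$, the correlator $\bra\xi\Phi_{m_1}(z_1)\cdots\Phi_{m_N}(z_N)\ket\Lambda$ is a linear form on
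\[
L=L_{m_N}(z_N)\otimes\cdots\otimes L_{m_1}(z_1),
\]
expanded in the $z_{p+1}/z_p$. A word $s$ defines a vector $u_s\in L$, as follows. Start from $u=1$ and read $s$ from right to left. A red letter replaces $u$ with $u\otimes\mathbf u_{m_p}$, and a black letter replaces it with $x^-_{i_k,l_k}u$.

Call $s$ \emph{admissible} if all $l_k\ge1$, or if $\ket\Lambda=\ket0$ and all $l_k\ge0$. The admissible $u_s$ span $L$ over $\Q(q,z_1,\ldots,z_N)$. Indeed, $L$ is simple for generic $z$ \cite{Ch}, so the $x^-_{i,l}$ generate it from its top vector. The modes $l\ge1$ suffice, because $\operatorname{ad}a^*_{i,1}$ is invertible on the finite-dimensional span of the $x^-_{i,l}$ in $\End L$.

Write $S_{m_1}(z_1)\cdots S_{m_N}(z_N)\ket\Lambda=z^\bullet\ket\eta$, where $z^\bullet$ is a monomial and $\ket\eta$ does not depend on $z$. Set
\[
\kappa(z)=z^\bullet\prod_{p<p'}\exp\Big(\sum_{k>0}\frac{1-\gamma^{2k}}{k}\,\mathsf B(k)^{-1}_{m_pm_{p'}}\,(z_{p'}/z_p)^k\Big).
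\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\g$ be any simple Lie algebra, $\ell\ge1$, and $m_1,\ldots,m_N\in I$.

\textup{(a)} In the extremal case, $\bra\lambda$ can be normalized so that, for every admissible word $s$,
\begin{equation}\label{eq:main}
\chi\big(Z_s,\cO_s(\cE_\lambda)\otimes\cL_s\big)=\frac1{\kappa(z)}\,\bra\lambda\Phi_{m_1}(z_1)\cdots\Phi_{m_N}(z_N)\ket0\,(u_s).
\end{equation}

\textup{(b)} For any $\bra\xi$, $\ket\Lambda$ and $v$, there is a class $\cE\in K(\X)\otimes\Q(q)[z_1,\ldots,z_N]$ such that, for every admissible word $s$ of dimension vector $v$,
\[
\chi\big(Z_s,\cO_s(\cE)\otimes\cL_s\big)=\frac1{\kappa(z)}\,\bra\xi\Phi_{m_1}(z_1)\cdots\Phi_{m_N}(z_N)\ket\Lambda\,(u_s).
\]
\end{theorem}
The proof has three steps. We reduce to correlators of currents, show that these are all of the form $P_\cE$, and identify $\cE$ in the extremal case.

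\subsubsection{Reduction to currents}
The quadratic relations between currents imply, in any order of the currents,
\[
\bra\xi x^-_{i_1}(w_1)x^-_{i_2}(w_2)\cdots\ket\eta=P_{\xi,\eta}(w)
\prod_{\substack{k<k'\\i_k=i_{k'}}}\frac{w_k-w_{k'}}{w_k-q_{i_k}^{-2}w_{k'}}
\prod_{\substack{k<k'\\i_k\sim i_{k'}}}\frac{\sigma_{i_ki_{k'}}}{w_k-q^{-b_{i_ki_{k'}}}w_{k'}},
\]
expanded in the $w_{k'}/w_k$. Here $P_{\xi,\eta}$ is a Laurent polynomial, symmetric in the variables of each node and independent of the order \cite{En}.

For an admissible mode, $\Delta(x^-_{i,l})(\ket\Lambda\otimes u)=\ket\Lambda\otimes x^-_{i,l}u$. For $l\ge1$ this follows from $x^-_{i,l}\in C^{-l}K_iU^+$, and for $l=0$ from $f_i\ket0=0$. Form the product of operators spelled by $s$, with $T_{m_p}(z_p)$ for each red letter and $w_k^{l_k}x^-_{i_k}(w_k)$ for each black letter, and let $\mathcal C_s$ be its matrix element between $\bra\xi$ and $\ket\Lambda$. By induction on $s$ and the intertwining property, the correlator takes the value $\CT\mathcal C_s$ on $u_s$.

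Move the $\Gamma^-$ to the left and the $S\Gamma^+$ to the right, using \eqref{eq:ope}. This gives
\[
\mathcal C_s=\kappa(z)\,P_{\xi',\eta}\,\cL_s\,\Omega_s,\qquad\bra{\xi'}=\bra\xi\prod_p\Gamma^-_{m_p}(z_p),
\]
where $\bra{\xi'}$ is polynomial in $z$.

The rational function $\mathcal C_s/\kappa$ is small. To see this, move the currents of $\Sigma$ to the far right. By \eqref{eq:exch} and the quadratic relations, this multiplies it by factors with finite nonzero limits as $t\to0$. The degree of a term in the variables of $\Sigma$ is now $\sum_{k\in\Sigma}l_k$ plus the energy of a vector obtained by applying these currents to $\ket\Lambda$. This energy is nonnegative. It is positive if $\ket\Lambda=\ket0$, because $\ket0$ spans the energy zero subspace of its summand. So the degree is positive in both admissible cases.

By Lemma~\ref{lem:ct}, it remains to show that $P_{\xi',\eta}$ is of the form $P_\cE$, and that in case (a) it is a nonzero constant multiple of $P_{\cE_\lambda}$.

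\subsubsection{Wheel conditions}
A \emph{string} of node $i$, length $j$ and head $y$ is a set of variables of node $i$ specialized to $y,q_i^{-2}y,\ldots,q_i^{-2(j-1)}y$. Let $\cF$ be the space of Laurent polynomials over $\Q(q)$, symmetric in the variables of each node, which vanish
\begin{itemize}
\item[(W1)] on any string of node $i$ and length $n_i+1$;
\item[(W2)] on any string of node $i$, length $g_{ii'}+1$ and head $q^{-b_{ii'}}w$, where $w$ is a variable of node $i'\sim i$.
\end{itemize}
Every $P_{\xi,\eta}$ lies in $\cF$. Condition (W1) is the theorem of Ding and Miwa \cite{DM} for integrable modules, applied to the subalgebra $U_{q_i}(\widehat{\mathfrak{sl}}_2)$ of node $i$, which acts on $\cB$ with level $n_i$. Condition (W2) is the consequence of the Serre relations found by Enriquez \cite{En}; the distribution identity that he needs for $G_2$ is proved in \cite{DJ}. Part (b) of the theorem therefore follows from the next statement.

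\begin{proposition}\label{prop:wheel}
The image of $K(\X)\otimes\Q(q)$ under $\cE\mapsto P_\cE$ is $\cF$.
\end{proposition}
\begin{proof}
If an element of the maximal torus of $G\times\C_q^\times$ fixes a point of $R^+\setminus\X$, then restricting to that point shows that $P_\cE$ vanishes at this element. This argument is taken from \cite{Zh}. For (W1), let $\eps_i$ be a Jordan block along the string. For (W2), add one nonzero entry of $B$. It goes from $w$ to the head of the string if $\sigma_{ii'}=1$, and otherwise from the last member $q^{b_{ii'}}w$ to $w$. These points are fixed and violate \eqref{eq:H}. Hence $P_\cE\in\cF$.

For the converse we use the Gordon filtration, as in \cite{FS,FJMM}. Let $\varphi_\nu$ specialize the variables to strings whose lengths are the parts of $\nu$, with independent heads. Order Jordan types totally, refining the dominance order. Given $0\ne P\in\cF$, take the largest $\nu$ with $\varphi_\nu P\neq0$. It is allowed, by (W1). Consider two strings with heads $y,y'$, lengths $j,j'$ and nodes $i,i'$.

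Suppose $i=i'$ and $j\ge j'$. Put $y'=q_i^{-2h}y$ with $-j'\le h\le-1$ or $j-j'<h\le j$. The two strings then regroup into a longer string and a shorter one, so $\varphi_\nu P$ vanishes. This gives $2\min(j,j')$ linear factors of $\varphi_\nu P$.

Suppose $i\sim i'$, and specialize the first string before the second. By (W2), each variable of the second string contributes $j-g_{ii'}$ linear factors, if this number is positive. We may also exchange the roles of the two strings. The better choice gives $jj'-\min(g_{i'i}j,g_{ii'}j')$ linear factors, counted with multiplicity.

Different pairs of strings give coprime factors. So $\varphi_\nu P$ is divisible by their product $\Theta_\nu$, which depends only on $\nu$.

Now apply $\varphi_{\nu'}$ to \eqref{eq:P}. A term survives only if the height increases strictly along each string. Then the $m$ longest strings of node $i$ have total length at most $\nu^i_1+\cdots+\nu^i_m$, so $\nu'$ is dominated by $\nu$. For $\nu'=\nu$ exactly one term survives, the one with heights $0,1,2,\ldots$ on each string. Take $A=1$ and count, in this term, the linear factors in the numerator minus those in the denominator. For two strings of the same node we get $2\min(j,j')$. For adjacent nodes we get $jj'-\min(g_{i'i}j,g_{ii'}j')$. Since $\Theta_\nu$ divides $\varphi_\nu P_{\cE_\nu[1]}$, the two agree up to a unit.

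Hence $\varphi_\nu P/\varphi_\nu P_{\cE_\nu[1]}$ is a Laurent polynomial, symmetric in the heads of strings of equal node and length. Every such polynomial is the specialization of some $A$ with coefficients in $\Q(q)$. Indeed, the power sums of $V_i^h/V_i^{h+1}$ specialize to multiples of the power sums of the heads of the strings longer than $h$. Subtracting $P_{\cE_\nu[A]}$ from $P$ lowers $\nu$, and we conclude by induction.
\end{proof}

\subsubsection{The extremal case}
Let $\rho_\nu(t)$ be the sum of $\alpha_i^\vee$ over the strings of $\nu$, of node $i$ and length $j$, such that $d_ij>t$. For allowed $\nu$, summing the counts above and using $(\alpha_i^\vee,\alpha_{i'}^\vee)=b_{ii'}/d_id_{i'}$, we find
\[
\deg\Theta_\nu=\mathsf e(v)-|v|+\frac12\int_0^{\ell r}(\rho_\nu(t),\rho_\nu(t))\,dt .
\]
In the extremal case the mean of $\rho_\nu$ on $[0,\ell r]$ is $\beta$. The form is positive definite, so
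\begin{equation}\label{eq:convex}
\deg\Theta_\nu\ge Q:=\mathsf e(v)-|v|+\tfrac{\ell r}2(\beta,\beta),\quad\text{with equality exactly for }\nu=\nu_0 .
\end{equation}
Let $P\in\cF$ be a nonzero homogeneous polynomial of degree $Q$. Its largest nonvanishing specialization must be $\varphi_{\nu_0}$, and $\varphi_{\nu_0}P$ is a constant times $\Theta_{\nu_0}$. So the homogeneous polynomials of degree $Q$ in $\cF$ form a space of dimension at most one. We exhibit two nonzero elements of it.

The first is $P_{\cE_\lambda}\prod_kw_k^{\mu_{i_k}-1}$. For $\nu=\nu_0$ and $A=1$, each term of \eqref{eq:P} has degree $0$. At $w_k=0$, with $i_k=i$, it has a pole of order
\[
\beta_i-1+\sum_{j:\,\sigma_{ij}=1}(n_j-g_{ji})\beta_j=\delta_i+\mu_i-1 .
\]
By \eqref{eq:El}, our element is therefore a polynomial of degree $\sum_iv_i(\delta_i+\mu_i-1)$. This equals $Q$, because
\[
\tfrac{\ell r}2(\beta,\beta)=\sum_in_i\beta_i^2-\sum_{\sigma_{ij}=1}n_ig_{ji}\beta_i\beta_j .
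\]
It is nonzero since its image under $\varphi_{\nu_0}$ is.

The second is $P_{\lambda,\mu}\prod_kw_k^{\mu_{i_k}-1}$. In case (a), $\ket\eta$ is a multiple of $\ket\mu$, and $\bra{\xi'}=\bra\lambda$ by minimality of the energy. So $P_{\lambda,\mu}$ is the polynomial to be identified. Conjugating by the $S_a$ the relations $x^-_{i,l}\ket0=0$, $l\ge0$, gives $x^-_{i,l}\ket\mu=0$ for $l\ge\mu_i$. Hence our element is a polynomial. The current correlator is homogeneous, of degree the energy difference $-D$. So our element has degree $-D+\mathsf e(v)+\ell r(\beta,\mu)-|v|=Q$.

To see that it is nonzero, note that $\ket0$ is a highest vector of weight $n_i$ for the copy of $U_{q_i}(\mathfrak{sl}_2)$ generated by $x^+_{i,1}$ and $x^-_{i,-1}$. Thus $(x^-_{i,-1})^{n_i}\ket0$ is a nonzero multiple of $\ket{-\alpha_i^\vee}$. Conjugating by the $S_a$ and iterating, we reach $\ket\lambda$ from $\ket\mu$ by a product of modes of the $x_i^-$.

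The two elements are therefore proportional. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Rational limit and $q$KZ equation}
We stay in the extremal case. Let $X\subset\X$ be the closure of the locus where each $V_i$ is free over $\C[\eps_i]/\eps_i^{n_i}$. As in \cite{ZJ}, the rational limit is obtained by substituting $q=e^{-\tau\hbar/2}$ and $z_p\mapsto e^{\tau z_p}$, and letting $\tau\to0$.

\begin{corollary}
After multiplication by $\tau^D$, both sides of \eqref{eq:main} tend to the equivariant volume
\begin{equation}\label{eq:vol}
\pm\prod_k(-d_{i_k}\hbar)^{-1}\int_{Y_s}[X],
\end{equation}
where $\pm$ is the sign of $\cL_s$ and $[X]$ is pulled back from $H^*_{G\times\C^\times}(R^+)$.
\end{corollary}
\begin{proof}
The locus in $\X$ where $\eps$ has Jordan type $\nu$ is a vector bundle over a product of nilpotent orbits. Between two Jordan blocks, the solutions $B$ of \eqref{eq:H} form a space of dimension $\min(g_{i'i}j,g_{ii'}j')$. So this locus has codimension $\deg\Theta_\nu+|v|$ in $R^+$. By \eqref{eq:convex}, $X$ is the unique largest component of $\X$, of codimension $Q+|v|$.

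Over the free locus, the flags defining $\cE_{\nu_0}[1]$ are forced to be $V_i^h=\eps_i^hV_i$, and the linear equations on $B$ have full rank. Hence $\cE_\lambda$ has rank one on $X$, and its Chern character begins with $[X]$. Now apply localization and Riemann--Roch to \eqref{eq:Y}, using $\dim Y_s=\mathsf e(v)+\sum v_i\mu_i-|v|=Q+D$.
\end{proof}

Let us compare this with \cite{ZJ}. For simply laced $\g$ and $\ell=1$ we have $X=\{\eps=0\}$, so $[X]$ is the Euler class of $\bigoplus\End V_i$. Its diagonal part cancels the prefactor in \eqref{eq:vol}. Its upper triangular part cuts out $\eps=0$ in $Y_s$. Its lower triangular part is dual to the bundle in which the moment map takes values. So \eqref{eq:vol} is, up to sign, the volume of the cycle cut out by the moment map, of dimension $D=\dim\Z$.

The image of this cycle in $\Z$ is built from a point by one of Nakajima's lowering operators for each black letter (see \cite{YZ}) and a Thom pullback for each red letter. Nakajima \cite{Na} identifies the top homology of $\Z$ with a weight space of the tensor product of fundamental $\g$-modules. Up to sign conventions, our cycles then correspond to the $u_s$ with all $l_k=0$, which span that space. Thus the volumes of the irreducible components of $\Z$ are entries of the rational limit of the correlator. In type A this is \cite[Theorem~1]{ZJ}, with bra and ket exchanged and with Yangian correlators understood as limits.

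Finally, Frenkel and Reshetikhin \cite{FR} proved that correlators of intertwiners between highest weight vectors solve the level $\ell$ $q$KZ equation, whose step is $q^{2r(\ell+h^\vee)}$ up to inversion. Theorem~\ref{thm:main}(b) writes each such solution built from the $\Phi_a$ as $\kappa$ times a vector of Euler characteristics. If $\lambda$ is zero or a minuscule coweight, then $\ket\lambda$ is a highest weight vector and part (a) applies. By Proposition~\ref{prop:poly}, the values of this solution on the $u_s$ are $\kappa/\mathcal D$ times Laurent polynomials with integer coefficients.

\section{Conclusion}
The formula of \cite{ZJ} is the rational, type A, level $1$ case of an identity valid for all untwisted quantum affine algebras and all levels. Several questions remain open.
\begin{itemize}
\item The classes $\cO_s(\cE_\lambda)$ are virtual. The last example below shows that they cannot simply be replaced by the irreducible components of $\Z$, and we prove no positivity statement.
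\item The $q$KZ equation is inherited from \cite{FR}; we give no geometric proof of it. Vertex operators of the Yangian double appear only through the limits of correlators.
\item Twisted affine algebras and elliptic cohomology are not treated.
\end{itemize}

\appendix
\section{Three examples}
\subsection{Jets of an orbital scheme}
Let $\g=\mathfrak{sl}_2$, so that $\Pi=\C[\eps]/\eps^\ell$. The matrix $x=\sum_a\sJ\eps^a\sI\,t^{\ell-1-a}$ has entries in $\C[t]/t^\ell$, and \eqref{eq:mom} gives $x^2=0$. So $\Z$ maps to a jet scheme of the scheme of strictly upper triangular matrices of square zero. The coefficient of $t^{j-1}$ in $x_{pp'}$ has weight $j\hbar+z_p-z_{p'}$.

Take $N=3$ and $v=\ell$, so that $D=2\ell$. The jet scheme $x_{12}x_{23}=0$ has $\ell+1$ components
\[
\{x_{12}=O(t^b),\ x_{23}=O(t^a)\},\qquad a+b=\ell,
\]
each of dimension $2\ell$. Let $s$ have $a$ black letters between the first two red letters and $b$ between the last two, all of mode $0$. Then $Z_s$ maps into the component labeled $(a,b)$, so the limit of \eqref{eq:main} is an integer multiple of its volume.

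Here $X$ is the nilpotent cone and $P_{\cE_{\nu_0}[1]}=\prod_{j=1}^\ell(1-q^{-2j})$. At $q=1$, the constant term in Lemma~\ref{lem:ct} factorizes, and the Euler characteristic equals
\[
(-1)^a\ell!\,(z_1-z_2)^{-a}(z_2-z_3)^{-b}(z_1-z_3)^{-\ell}.
\]
This fixes the integer. With the normalization of Proposition~\ref{prop:poly}, the rational level $\ell$ correlator on $u_s$ is the following multiple of the multidegree of the component:
\[
(-1)^a\,\ell!\ \prod_{j=1}^b(j\hbar+z_1-z_2)\prod_{j=1}^a(j\hbar+z_2-z_3).
\]

\subsection{A non simply laced case}
Let $\g=\mathfrak{so}_5$ with node $1$ long, and take $\ell=1$, $m_1=m_2=1$, $\lambda=0$. Then $v=(2,2)$, $D=2$ and $X=\{\eps_1=0,\ \eps_2^2=0\}$. Let $s$ have black letters of nodes $1,2,2,1$ and mode $0$ between the two red letters. We have
\[
P_{\cE_\lambda}=(1-q^{-2})(1-q^{-4})^3\,w_2w_3\,(1-q^{-4}w_1/w_4)(1-q^{-4}w_4/w_1).
\]
The variety $Y_s$ is a rank $2$ bundle over $\mathbb P^2$. At its three fixed points, $w_4=w_2=z_2$, $w_3=q^2z_2$ and $w_1/z_2\in\{q^{-4},q^2,q^4\}$. Only $w_1=q^2z_2$ contributes, and
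\[
\chi(Z_s,\cO_s(\cE_\lambda)\otimes\cL_s)=-\frac{1+q^{-2}}{(z_1-q^4z_2)(z_1-q^6z_2)} .
\]
The two poles correspond to the trivial path and to $B_{12}\eps_2B_{21}$, as Proposition~\ref{prop:poly} predicts.

\subsection{Excess dimension}
Let $\g=\mathfrak{sl}_2$, $\ell=N=4$ and $\lambda=0$, so that $D=16$. Take $V=(\C[t]/t^4)^2$ and $\eps=t$. Given $2\times2$ matrices $M,M'$ over $\C[t]/t^4$, put $\sI=(-M\ \ 1)$, and let $\sJ$ apply $\binom{M'}{MM'}$ and take the coefficient of $t^3$. Distinct pairs give distinct points of $\M$, with
\[
x=\begin{pmatrix}-M'M&M'\\-MM'M&MM'\end{pmatrix}.
\]
Impose $M_{ab}=O(t^{2+a-b})$ and $M'_{ab}=O(t^{1+a-b})$, which leaves $8+12$ parameters. Then $x$ is strictly upper triangular as soon as the coefficients of $t^3$ on the diagonals of $MM'$ and $M'M$ vanish. These are only three equations, since the two traces agree. Hence $\dim\Z\ge17>D$.

\end{document}
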